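\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defeq}{:=}
\newcommand{\Reg}{\mathsf{Reg}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\Lap}{\mathsf{Laplace}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\ltwo}[1]{\|#1\|_2}
\newcommand{\linf}[1]{\|#1\|_\infty}
\DeclareMathOperator*{\argmin}{argmin}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Tilts and restarts to lower the price of privacy in \\
  online convex optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

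\begin{abstract}
  We study differentially private online convex optimization against an
  oblivious adversary.
  For Lipschitz, possibly non-smooth losses in $d$ dimensions, we give an
  $(\eps,\delta)$-private learner with regret
  $O(\sqrt{T}) + \widetilde{O}(d/\eps)$ over $T$ rounds.
  This removes the polynomial dependence on $T$ from the privacy term
  $\sqrt{d}\,T^{1/3}/\eps^{2/3}$ of earlier work.
  It also identifies the minimax regret in every fixed dimension, up to
  logarithmic factors, under both pure and approximate privacy.
  A companion result for prediction with $N$ experts gives regret
  $O(\sqrt{T}\log^2 N) + T^{o(1)}/\eps$ under pure privacy whenever
  $\log N = T^{o(1)}$.
\end{abstract}

\section{Introduction}

Areces, Duchi, and Sommers~\cite{ArecesDuSo26} control a non-smooth
empirical minimizer by randomizing it.
A random tilt gives the minimizer an explicit density, and integrating
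against that density takes the place of uniform convergence.
We also use random points with explicit densities, in private online convex
optimization~\cite{JainKoTh12}.
In that problem, an adversary fixes convex losses $f_1, \ldots, f_T$ on a
compact convex set $X \subset \R^d$ with non-empty interior.
In round $t$, the learner chooses $x_t \in X$ and then observes $f_t$, with
the goal of keeping the regret
\begin{equation*}
  \Reg_T \defeq \E\bigg[\sum_{t = 1}^T f_t(x_t)\bigg]
  - \inf_{u \in X} \sum_{t = 1}^T f_t(u)
\end{equation*}
small.
The learner is \emph{$(\eps,\delta)$-private}~\cite{DworkRo14} if, whenever
two loss sequences differ in a single round, the corresponding laws $P, P'$
of $(x_1, \ldots, x_T)$ satisfy $P(A) \le e^\eps P'(A) + \delta$ for all
events $A$.
We say \emph{$\eps$-private} when $\delta = 0$.

For linear losses, privacy adds only $\widetilde{O}(\textup{poly}(d)/\eps)$
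to the non-private regret $\sqrt{T}$~\cite{AgarwalSi17}.
Whether the same holds for convex losses has remained open.
To our knowledge, the best guarantees for Lipschitz convex losses are, up to
logarithmic factors,
\begin{equation}
  \label{eqn:known}
  \sqrt{T} + \min\bigg\{d^{1/4} \sqrt{\frac{T}{\eps}},\;
  \frac{\sqrt{d}\, T^{1/3}}{\eps^{2/3}}\bigg\},
\end{equation}
where the first term in the minimum is due to Kairouz et
al.~\cite{KairouzMcSoThThXu21} and the second to Asi, Koren, Liu, and
Talwar~\cite{AsiKoLiTa24}.
The latter authors also show, for prediction with experts, that a natural
family of rarely switching learners cannot improve on $T^{1/3}/\eps^{2/3}$.

We show that the price of privacy need not grow polynomially with $T$.
Our learner holds a few particles drawn from the density proportional to
\begin{equation*}
  \exp\Big(-\beta \sum_{i \le s} f_i(x)
  - \frac{\lambda}{2} \ltwo{x - x_0}^2\Big).
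\end{equation*}
As new losses arrive, it reweights the particles at \emph{twice} the rate
$\beta$, with a random tilt in the weights, and plays their weighted mean.
It redraws the particles once the density has moved a constant amount in
total variation, and after about $d \log T$ redraws it discards the past.
A special case of our main theorem is the following.

\begin{corollary}
  \label{corollary:lipschitz}
  Let $X$ have diameter at most $1$ and let the losses be convex and
  $1$-Lipschitz, both for the $\ell_2$-norm.
  For $T \ge 3$, $\eps \in (0, 1]$, and $\delta \in (0, \frac12]$, there is
  an $(\eps,\delta)$-private learner with
  \begin{equation*}
    \Reg_T \le O(1) \left[\sqrt{T} + \frac{d}{\eps}
      \Big(\log^4 T + \log^2 T \sqrt{\log (1/\delta)}\Big)\right],
  \end{equation*}
  and there is an $\eps$-private learner with
  $\Reg_T \le O(1) [\sqrt{T} + \eps^{-1} d^2 \log^4 T]$.
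\end{corollary}

When $X$ has diameter $1$ and $\delta \le \eps$, every private learner has
worst-case regret at least a constant multiple of
$\min\{T, \sqrt{T} + 1/\eps\}$; Appendix~\ref{sec:lower} recalls the
standard argument.
In each fixed dimension, the corollary therefore determines the minimax
regret to within powers of $\log T$, for every $\delta \in [0, \eps]$.
At $\eps = T^{-1/2}$, for instance, it replaces the $T^{2/3}$
of~\eqref{eqn:known} by $\widetilde{O}(\sqrt{T})$.

For growing dimension, the corollary improves on the privacy term
in~\eqref{eqn:known} once $T \gg d^{3/2}/\eps$, ignoring logarithms.
This is the entire range in which the cube-root term attains the minimum
there, because that term equals
$(d/\eps)^{1/3} (d^{1/4}\sqrt{T/\eps})^{2/3}$.

\subsection{The general regret bound}

Neither Euclidean geometry nor Lipschitz continuity is essential.
Let $\mathcal{F}$ be a class of convex functions $X \to [0, 1]$, and let
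$\mu$ be a probability measure on $X$ with a positive log-concave density.
We describe the pair $(\mathcal{F}, \mu)$ by two numbers, $\Lambda \ge 1$ and
$v \in (0, \frac14]$.
The first controls the mass of small copies of $X$: we require
\begin{equation}
  \label{eqn:mass}
  \mu\big(u + (X - u)/T\big) \ge e^{-\Lambda}
  \quad \mbox{for all } u \in X.
\end{equation}
The second is a sub-Gaussian constant: for every probability measure
$dp \propto e^{-h} d\mu$ with $h$ bounded and convex, we require
\begin{equation}
  \label{eqn:subgaussian}
  \log \E_p\big[e^{a (f - \E_p f)}\big] \le \frac{a^2 v}{2}
  \quad \mbox{for all } f \in \mathcal{F},\ a \in \R.
\end{equation}

\begin{theorem}
  \label{theorem:general}
  Let $T \ge 3$, $\eps \in (0, 1]$, and $\delta \in [0, \frac12]$, and let
  conditions~\eqref{eqn:mass} and~\eqref{eqn:subgaussian} hold.
  Define $\kappa \defeq \min\{\Lambda, \sqrt{v \Lambda \log(1/\delta)}\}$,
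  with $\kappa = \Lambda$ if $\delta = 0$.
  Then there is an $(\eps,\delta)$-private learner for losses in
  $\mathcal{F}$ with
  \begin{equation*}
    \Reg_T \le O(1) \left[\sqrt{v \Lambda T}
      + \frac{\Lambda}{\eps} \big(\log^3 T + \kappa \log T\big)\right].
  \end{equation*}
\end{theorem}

To obtain Corollary~\ref{corollary:lipschitz}, subtract from each loss its
minimum, fix $x_0 \in X$, and give $\mu$ density proportional to
$\exp(-\frac{\lambda}{2} \ltwo{x - x_0}^2)$ on $X$, where
$\lambda = 4 d \log T$.
The left side of~\eqref{eqn:mass} is at least $T^{-d} e^{-\lambda/2}$, so we
may take $\Lambda = \lambda$.
Each $p$ in~\eqref{eqn:subgaussian} is $\lambda$-strongly log-concave, and
under such measures $1$-Lipschitz functions satisfy~\eqref{eqn:subgaussian}
with $v = 1/\lambda$~\cite{BobkovLe00,Ledoux01}.
Thus $v \Lambda = 1$, and the corollary follows.

For arbitrary convex losses with values in $[0,1]$, we may instead take $\mu$
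uniform, $\Lambda = d \log T$, and, by Hoeffding's lemma, $v = \frac14$.
For $\delta > 0$ this gives regret
$O(\sqrt{d T \log T}) + \widetilde{O}(d^{3/2}/\eps)$.

\subsection{Remarks and earlier work}

Two lines of work lead to~\eqref{eqn:known}.
The first releases noisy sums of
gradients~\cite{SmithTh13,KairouzMcSoThThXu21}; for nonlinear losses the
gradients react to the noise, which is costly.
The second makes a learner private by having it switch
rarely~\cite{AsiFeKoTa23,AgarwalKaSiTh23,AgarwalKaSiTh24,AsiKoLiTa24}, and it
pays for a number of switches that is polynomial in $T$.
Our learner moves in every round, so lower bounds for rarely switching
learners do not apply to it.

Like the estimator of~\cite{ArecesDuSo26}, our particles have an explicit
density.
As its authors point out, their tilted estimator is not private for
non-smooth losses.
Our density lacks the Jacobian responsible for this
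(Section~\ref{sec:learner}), so their Pfaffian expansion of that Jacobian
plays no part here.
Our sampler is the regularized exponential
mechanism~\cite{McSherryTa07,GopiLeLi22}, which Agarwal et
al.~\cite{AgarwalKaSiTh24} already use in the online problem.

Several other ingredients are also known.
Our private weights are those of Agarwal and Singh~\cite{AgarwalSi17}, built
on tree aggregation~\cite{DworkNaPiRo10,ChanShSo11}.
Redrawing particles only when their target has drifted is standard in
sequential Monte Carlo~\cite{LiuCh95}.
The new step is to earn a fixed amount of negative regret at every redraw
and to spend it on restarts, which limits how many draws any one loss can
influence.

We do not settle the dependence on the dimension.
The known lower bounds come from batch optimization and scale as
$\sqrt{d}/\eps$ for small $\delta > 0$ and as $d/\eps$ for
$\delta = 0$~\cite{BassilySmTh14}.
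We also leave computation aside: the learner samples from, and integrates
against, log-concave densities exactly.

Finally, a related argument applies to prediction with $N$ experts, where $X$
is the probability simplex in $\R^N$ and $f_t(x) = \ip{g_t}{x}$ with
$g_t \in [0,1]^N$.
Up to logarithms, the known privacy terms there are
$N/\eps$~\cite{AgarwalSi17} and, for $\delta > 0$,
$T^{1/3}/\eps^{2/3}$~\cite{AsiKoLiTa24}.
For $\delta = 0$ and large $N$, the bound of Asi et al.~\cite{AsiFeKoTa23}
has order $\sqrt{T}/\eps$.

\begin{theorem}
  \label{theorem:experts}
  Let $N \ge 2$, $T \ge 3$, $\eps \in (0, 1]$, and
  $\Gamma \defeq \lceil 2 \log N \rceil$.
  There is an $\eps$-private learner for $N$ experts with
  \begin{equation*}
    \Reg_T \le O(1) \log^2 N \left[\sqrt{T} + \frac{\log^3 T}{\eps}
      \exp\Big(\sqrt{8 \log T \log \Gamma}\Big)\right].
  \end{equation*}
\end{theorem}
\noindent
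When $\log N = T^{o(1)}$, this is within a factor $T^{o(1)}$ of
$\sqrt{T} + 1/\eps$.
Section~\ref{sec:proof-experts} contains the proof.

\paragraph{Notation}
We write $O(1)$ for numerical constants, and $\widetilde{O}$ hides powers of
$\log T$ and $\log(1/\delta)$.
We set $\ell \defeq \lceil \log_2 T \rceil \ge 2$.
The distribution $\Lap(b)$ has density $\frac{1}{2b} e^{-|z|/b}$, and
$\TV(p, p') \defeq \sup_A |p(A) - p'(A)|$.
Appendix~\ref{sec:facts} states the standard privacy facts (P1)--(P4) that
we use.

\section{Regret and privacy of the learner}
\label{sec:learner}

We begin with an informal account, on which none of the proofs depend.
Ignore the constraint, suppose the losses are smooth, and let
$V(x) = \beta \sum_{i \le s} f_i(x) + \frac{\lambda}{2}\ltwo{x - x_0}^2$.
If $Z$ has density $q$, then as in~\cite{ArecesDuSo26}, the tilted minimizer
$\argmin_x \{V(x) - \ip{Z}{x}\}$ has density
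\begin{equation*}
  q(\nabla V(x)) \det \nabla^2 V(x).
\end{equation*}
A single sharply curved loss can dominate the determinant, which destroys
privacy.
For one choice of $q$, however, the product is proportional to $e^{-V(x)}$.
(This $q$ is the moment measure of $V$~\cite{CorderoKl15}.)
Call the resulting law $p$.
A further convex loss $h$ then multiplies $p$ by the likelihood ratio
$\xi = e^{-\beta h}/\E_p e^{-\beta h}$, which depends on the older data only
through its normalization.
We can thus follow new losses by reweighting old draws.

Exponential weights at rate $\beta$ lose about
$-\frac{1}{\beta} \log \E_p e^{-\beta h}$ on $h$, and these terms telescope
to the best total loss plus $O(\Lambda/\beta)$.
Reweighting at rate $2\beta$ instead loses about
\begin{equation*}
  -\frac{1}{2\beta} \log \E_p e^{-2 \beta h}
  = -\frac{1}{\beta} \log \E_p e^{-\beta h}
  - \frac{1}{2\beta} \log \E_p [\xi^2].
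\end{equation*}
By the time $\xi$ is far enough from $1$ to require a redraw, the last term
is a gain of order $1/\beta$.
After $O(\Lambda)$ redraws, the gains have paid for the $O(\Lambda/\beta)$,
and the learner can start over at no cost.
The danger is that $\E_p[\xi^2]$ may come from a set too small for a few
particles to find.
Convexity rules this out.

\subsection{A single epoch}

We first record the private weighting scheme.
Given loss vectors $g_1, g_2, \ldots \in [0,1]^m$ with sums
$G_k = \sum_{i \le k} g_i$, a rate $\eta > 0$, and a tilt $z \in \R^m$,
define the probability vectors $w_k(z)$ by
\begin{equation*}
  w_{k,j}(z) \propto \exp\big(-\eta (G_{k-1,j} - z_j)\big),
  \quad j = 1, \ldots, m.
\end{equation*}

\begin{lemma}
  \label{lemma:weights}
  Let $\eps_0 > 0$ and $\eta \in (0,1]$ satisfy
  $\theta \defeq 4 \eta m \ell (\ell + \log 2m)/\eps_0 \le 1$.
  There are random tilts $Z_1, \ldots, Z_T$, with law independent of the
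  losses, such that $(w_k(Z_k))_{k \le T}$ is $\eps_0$-private.
  Moreover, for all fixed $n \le T$, $g_k \in [0,1]^m$, and $c_k \in [0,1]$,
  \begin{equation*}
    \E\bigg[\sum_{k = 1}^n \ip{w_k(Z_k)}{g_k}\bigg]
    \le -\frac{1}{\eta} \log \bigg(\frac{1}{m} \sum_{j = 1}^m
    e^{-\eta G_{n,j}}\bigg) + \frac{\theta}{\eta}
    + e \eta \sum_{k = 1}^n \sum_{j = 1}^m w_{k,j}(0) (g_{k,j} - c_k)^2.
  \end{equation*}
\end{lemma}
\noindent
The construction is that of~\cite{AgarwalSi17}.
We need this second-order form of the bound, so we give a proof in
Appendix~\ref{sec:proof-weights}.

Now fix the constants and the number of particles,
\begin{equation*}
  \tau \defeq 2^{-10}, \qquad
  \gamma \defeq \log(1 + \tau^2/4), \qquad
  m \defeq C_0 \ell,
\end{equation*}
where $C_0$ is a numerical integer so large that
\begin{equation}
  \label{eqn:m-large}
  \frac{40}{\sqrt{m}} + 5 T \, 8^{-m} \le \frac{\gamma}{4}
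  \quad \mbox{for all } T \ge 3.
\end{equation}
For a sufficiently small numerical constant $c_0 > 0$, set
\begin{equation}
  \label{eqn:beta}
  \beta \defeq \min\bigg\{\sqrt{\frac{\Lambda}{v T}},\;
  \frac{c_0 \eps}{\ell^3 + \kappa \ell}\bigg\}.
\end{equation}
We use Lemma~\ref{lemma:weights} with $\eta = 2\beta$ and
$\eps_0 = \eps/4$.
For $c_0$ small enough, $\beta \le \tau/4$ and $\theta \le \gamma/4$.

An \emph{epoch started from $p$} runs as follows.
Draw particles $Y_1, \ldots, Y_m$ independently from $p$.
Number the losses of the epoch $f_1, f_2, \ldots$, and let
$g_k = (f_k(Y_j))_{j \le m}$.
With fresh tilts $Z_k$, play
\begin{equation*}
  x_k = \sum_{j = 1}^m w_{k,j}(Z_k) Y_j \in X
\end{equation*}
in the $k$th round of the epoch.

\begin{proposition}
  \label{proposition:epoch}
  Let $dp \propto e^{-h} d\mu$ with $h$ bounded and convex.
  Fix $f_1, \ldots, f_n \in \mathcal{F}$ with $n \le T$, and let
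  $h_k = \sum_{i \le k} f_i$ and $dp_k \propto e^{-\beta h_k} dp$.
  If $\TV(p_k, p) \le \tau$ for all $k \le n$, then the epoch started from
  $p$ satisfies
  \begin{equation*}
    \E\bigg[\sum_{k = 1}^n f_k(x_k)\bigg]
    \le -\frac{1}{\beta} \log \E_p e^{-\beta h_n}
    - \frac{\log(1 + 4 \TV(p_n, p)^2)}{2 \beta}
    + \frac{\gamma}{4 \beta} + O(1) \beta v n.
  \end{equation*}
\end{proposition}

We prove the proposition in Section~\ref{sec:proof-epoch}.
Assuming it, we obtain Theorem~\ref{theorem:general} in three steps.
\begin{enumerate}[leftmargin=*,label=(\arabic*)]
\item \label{item:stop}
  We end each epoch by a noisy test of the drift in total variation.
  The test does not look at the particles, so the proposition applies
  conditionally on its outcomes.
\item \label{item:restart}
  We group the epochs into phases of $M = O(\Lambda)$ epochs, and show that
  the gains within a phase pay for a restart at its end.
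\item \label{item:privacy}
  We account for privacy.
  A loss affects the weights of one epoch, and the draws and tests of at
  most $M$ epochs.
\end{enumerate}

\subsection{Step~\ref{item:stop}: ending the epochs}

For $0 \le r \le t \le T$, define the measures and potentials
\begin{equation*}
  dp_{r,t} \propto \exp\Big(-\beta \sum_{r < i \le t} f_i\Big) d\mu
  \quad \mbox{and} \quad
  \Phi_{r,t} \defeq -\frac{1}{\beta} \log \E_\mu
  \exp\Big(-\beta \sum_{r < i \le t} f_i\Big).
\end{equation*}
Let $M \defeq \lceil 8 \Lambda/\gamma \rceil$ and
$b \defeq \tau/(100 \ell)$.
Draw independent noise variables $\nu_0, \ldots, \nu_{T-1} \sim \Lap(b)$ and
$\nu_1', \ldots, \nu_T' \sim \Lap(2b)$.

The learner keeps track of the time $r$ at which the current phase began and
the time $s$ at which the current epoch began, with $r = s = 0$ initially.
Beginning in round $s + 1$, it runs an epoch started from $p_{r,s}$.
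The epoch \emph{completes} at the end of the first round $t > s$ for which
\begin{equation}
  \label{eqn:test}
  \TV(p_{r,t}, p_{r,s}) + \nu_t' \ge \frac{\tau}{2} + \nu_s,
\end{equation}
and the learner then sets $s = t$.
If this was the $M$th epoch of the phase, the phase also completes, and the
learner sets $r = t$.
Everything halts after round $T$, so only the last epoch and the last phase
can be incomplete.
This specifies the learner.

For fixed losses, the boundaries of all epochs and phases are functions of
$(\nu, \nu')$ alone.
Let $\mathcal{E}$ be the event that all $2T$ noise variables have magnitude
at most $\tau/8$, so that
\begin{equation*}
  \P(\mathcal{E}^c) \le 2 T e^{-\tau/(16 b)} \le 2 T e^{-6 \ell}
  \le \frac{1}{T}.
\end{equation*}
On $\mathcal{E}$, we have $\TV(p_{r,t}, p_{r,s}) \le 3\tau/4$ whenever the
test~\eqref{eqn:test} fails, and $\TV(p_{r,t}, p_{r,s}) \ge \tau/4$ whenever
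it succeeds.
One round moves the measure by at most $\beta \le \tau/4$ in total
variation, because $dp_{r,t}/dp_{r,t-1} \ge e^{-\beta}$.
The drift is therefore at most $\tau$ in every round of every epoch,
including its final round.

Condition on a value of $(\nu, \nu')$ in $\mathcal{E}$, and consider an epoch
consisting of rounds $s + 1, \ldots, t$.
The first term in the bound of Proposition~\ref{proposition:epoch} equals
$\Phi_{r,t} - \Phi_{r,s}$.
If the epoch completes, the second term is at most $-\gamma/(2\beta)$.
Hence
\begin{equation}
  \label{eqn:one-epoch}
  \E\bigg[\sum_{s < i \le t} f_i(x_i) \,\Big|\, \nu, \nu'\bigg]
  \le \Phi_{r,t} - \Phi_{r,s} + O(1) \beta v (t - s)
  + \frac{\gamma}{4\beta} \cdot
  \begin{cases} -1 & \mbox{if it completes,} \\
    +1 & \mbox{otherwise.} \end{cases}
\end{equation}

\subsection{Step~\ref{item:restart}: paying for the restarts}

Fix $u \in X$.
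By convexity, every $f \in \mathcal{F}$ satisfies $f \le f(u) + 1/T$ on the
set $u + (X - u)/T$.
Condition~\eqref{eqn:mass} and $\beta \le 1 \le \Lambda$ then give
\begin{equation}
  \label{eqn:potential}
  \Phi_{r,t} \le \sum_{r < i \le t} f_i(u) + 1 + \frac{\Lambda}{\beta}
  \le \sum_{r < i \le t} f_i(u) + \frac{2 \Lambda}{\beta}.
\end{equation}

Sum inequality~\eqref{eqn:one-epoch} over the epochs of a phase consisting of
rounds $r + 1, \ldots, t$.
The potentials telescope, and $\Phi_{r,r} = 0$.
If the phase is complete, its gains total
$M \gamma/(4\beta) \ge 2 \Lambda/\beta$, which cancels the last term
of~\eqref{eqn:potential}.
Thus on $\mathcal{E}$,
\begin{equation*}
  \E\bigg[\sum_{r < i \le t} \big(f_i(x_i) - f_i(u)\big)
    \,\Big|\, \nu, \nu'\bigg] \le O(1) \beta v (t - r).
\end{equation*}
For an incomplete phase, the same bound holds after adding
$2\Lambda/\beta + \gamma/(4\beta) \le 3 \Lambda/\beta$.

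At most one phase is incomplete, and off $\mathcal{E}$ the regret is at most
$T$.
Summing over the phases and taking a supremum over $u$, we obtain
\begin{equation*}
  \Reg_T \le \frac{3 \Lambda}{\beta} + O(1) \beta v T + 1.
\end{equation*}
The choice~\eqref{eqn:beta} of $\beta$ gives the regret bound in
Theorem~\ref{theorem:general}.

\subsection{Step~\ref{item:privacy}: accounting for privacy}

Fix two sequences of losses in $\mathcal{F}$ that differ only in round
$t^\star$, and use primes for the measures built from the second.
We start with a standard calculation for one draw, in which $D_\alpha$
denotes the R\'enyi divergence.

\begin{lemma}
  \label{lemma:one-draw}
  Let $p = p_{r,t}$ and $p' = p'_{r,t}$ for any $r \le t$.
  Then $e^{-2\beta} \le dp/dp' \le e^{2\beta}$.
  Moreover, $D_\alpha(p \,\|\, p') \le 2 \alpha \beta^2 v$ for all
  $\alpha > 1$, and $\TV(p, p') \le \beta \sqrt{v}$.
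\end{lemma}
\begin{proof}
  We may assume $r < t^\star \le t$, as otherwise $p = p'$.
  Let $\phi$ be the function $f'_{t^\star} - f_{t^\star}$, centered to have
  mean zero under $p$.
  Then $dp/dp' = e^{\beta \phi} \, \E_p e^{-\beta \phi}$.
  The values of $\phi$ lie in an interval of length $2$, which gives the
  first claim.
  By~\eqref{eqn:subgaussian} and Cauchy--Schwarz,
  $\log \E_p e^{a \phi} \le 2 a^2 v$, so
  \begin{equation*}
    D_\alpha(p \,\|\, p')
    = \frac{\log \E_p e^{(\alpha - 1) \beta \phi}}{\alpha - 1}
    + \log \E_p e^{-\beta \phi} \le 2 \alpha \beta^2 v.
  \end{equation*}
  For the last claim, let $\alpha \downarrow 1$ and apply Pinsker's
  inequality.
\end{proof}

For fixed $r$ and $s$, the lemma and the triangle inequality show that each
statistic $\TV(p_{r,t}, p_{r,s})$ changes by at most $2 \beta \sqrt{v}$
between the two sequences.
By (P2), the outcome of the sequential test~\eqref{eqn:test} is therefore
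$\eps_1$-private, where
\begin{equation*}
  \eps_1 \defeq \frac{4 \beta \sqrt{v}}{b} = O(1) \beta \ell \sqrt{v}
  \le \frac{\eps}{4}
\end{equation*}
for $c_0$ small enough.

Let the \emph{record} of an epoch consist of its particles, the outcome of
its test (the completion time, if any), and the weights used in its rounds.
The plays are functions of the records, so it suffices to show that the
sequence of records is private.
The earlier records determine $r$ and $s$, and each epoch uses fresh
randomness.
We split the sequence into three parts.

\paragraph{Through the epoch containing $t^\star$}
Consider an epoch with $s < t^\star$.
Its particles have the same law under both sequences.
Given the particles, at most one of its loss vectors differs, so its weights
are $\eps/4$-private by Lemma~\ref{lemma:weights}.
Its test is also $\eps/4$-private, so its record is $\eps/2$-private.
In addition, on the event that the epoch ends before round $t^\star$, the two
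laws of its record coincide.

Now decompose the law of the first part according to its number of epochs.
Each summand is a product of conditional laws.
All factors but the last are restricted to epochs ending before $t^\star$,
and so agree under the two sequences.
The last factor changes by a multiple of at most $e^{\eps/2}$.
The first part is thus $\eps/2$-private.

\paragraph{The rest of that phase}
Condition on the first part.
Fewer than $M$ epochs remain in the phase containing $t^\star$.
In each of them, the weights given the particles do not involve round
$t^\star$, so we need only account for $m$ draws and one test.

Suppose first that $\kappa = \Lambda$.
By Lemma~\ref{lemma:one-draw} and (P3), these epochs together are private
with parameter
\begin{equation*}
  M (2 m \beta + \eps_1) \le O(1) \Lambda \ell \beta
  \le O(1) c_0 \eps \le \frac{\eps}{2}.
\end{equation*}
Otherwise, $\delta > 0$ and $\kappa = \sqrt{v \Lambda \log(1/\delta)}$.
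By Lemma~\ref{lemma:one-draw} and (P4), the epochs together are
$\rho$-concentrated private with
\begin{equation*}
  \rho = M \Big(2 m \beta^2 v + \frac{\eps_1^2}{2}\Big)
  \le O(1) \, v \Lambda \ell^2 \beta^2
  \le O(1) \frac{c_0^2 \eps^2}{\log(1/\delta)}.
\end{equation*}
Because $\eps \le 1$ and $\delta \le \frac12$, we have
$\rho + 2\sqrt{\rho \log(1/\delta)} \le \eps/2$ for $c_0$ small enough.
In both cases, the second part is conditionally
$(\eps/2, \delta)$-private.

\paragraph{Later phases}
These have $r \ge t^\star$, so their conditional law is the same under both
sequences.
By (P3), the whole sequence of records is $(\eps,\delta)$-private.
This proves Theorem~\ref{theorem:general}.

\section{Proof of Proposition~\ref{proposition:epoch}}
\label{sec:proof-epoch}

Define the likelihood ratios and their empirical second moments,
\begin{equation*}
  \xi_k \defeq \frac{dp_k}{dp} = \frac{e^{-\beta h_k}}{\E_p e^{-\beta h_k}}
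  \quad \mbox{and} \quad
  W_k \defeq \frac{1}{m} \sum_{j = 1}^m \xi_k(Y_j)^2,
  \qquad 0 \le k \le n.
\end{equation*}
The gain of the epoch will be $\frac{1}{2\beta} \log W_n$, so we must show
that $m$ particles suffice to estimate $\E_p[\xi_n^2]$.
We first use convexity to pass from total variation to a fourth moment.
We then control the particle averages and substitute into
Lemma~\ref{lemma:weights}.

\subsection{Moments of log-concave likelihood ratios}

In general, closeness in total variation says nothing about the higher
moments of a likelihood ratio.
It does when the measure and the ratio are both log-concave.

\begin{lemma}
  \label{lemma:moments}
  Let $p$ have a log-concave density on $X$, and let $dp' = \xi \, dp$ be a
  probability measure, where $\xi > 0$ and $\log \xi$ is concave.
  If $\TV(p', p) \le \tau = 2^{-10}$, then
  \begin{equation*}
    p(\xi < \tfrac12) \le 2 \tau, \qquad
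    \E_p[\xi^4] \le 24, \qquad
    \E_p[\xi^2] \ge 1 + 4 \TV(p', p)^2.
  \end{equation*}
\end{lemma}
\begin{proof}
  We have $\E_p (1 - \xi)_+ = \E_p (\xi - 1)_+ = \TV(p', p)$.
  Markov's inequality gives $p(\xi < \frac12) \le 2\tau$ and
  $p(\xi \ge 2) \le \tau$.
  Jensen's inequality gives
  $\E_p[\xi^2] - 1 = \E_p (\xi - 1)^2 \ge 4 \TV(p', p)^2$.

  For the fourth moment, let $S(a) \defeq p(\log \xi \ge a)$.
  The set $\{(x, a) : x \in X,\ \log \xi(x) \ge a\}$ is convex.
  By Pr\'ekopa's theorem that marginals of log-concave functions are
  log-concave~\cite{Prekopa73}, the function $S$ is log-concave.
  Since $S(-\log 2) \ge \frac12$ and $S(\log 2) \le \tau$, for each integer
  $j \ge 0$ we obtain
  \begin{equation*}
    p(\xi \ge 2 \cdot 4^j)
    \le S(\log 2) \bigg(\frac{S(\log 2)}{S(-\log 2)}\bigg)^j
    \le \tau (2 \tau)^j.
  \end{equation*}
  Consequently,
  \begin{equation*}
    \E_p[\xi^4]
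    \le 16 + \sum_{j \ge 0} (2 \cdot 4^{j + 1})^4 \, \tau (2\tau)^j
    = 16 + 2^{12} \tau \sum_{j \ge 0} (2^9 \tau)^j = 24. \qedhere
  \end{equation*}
\end{proof}

The lemma applies to every $\xi_k$, because $p$ is log-concave, $h_k$ is
convex, and $\TV(p_k, p) \le \tau$.

\subsection{From integrals to particles}

If at least half of the particles satisfy $\xi_k(Y_j) \ge \frac12$, then
$W_k \ge \frac18$.
A union bound over subsets of the particles therefore gives
\begin{equation}
  \label{eqn:small-W}
  \P(W_k < \tfrac18) \le 2^m (2 \tau)^{m/2} \le 8^{-m}.
\end{equation}
We use this bound twice, first for the gain.

\begin{lemma}
  \label{lemma:gain}
  We have
  \begin{equation*}
    \E[\log W_n] \ge \log\big(1 + 4 \TV(p_n, p)^2\big)
    - \frac{40}{\sqrt{m}} - (T + 2) 8^{-m}.
  \end{equation*}
\end{lemma}
\begin{proof}
  Let $\omega = \E[W_n] = \E_p[\xi_n^2]$.
  Lemma~\ref{lemma:moments} gives
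  $1 + 4\TV(p_n, p)^2 \le \omega \le 5$ and $\Var(W_n) \le 24/m$.
  The logarithm is $8$-Lipschitz on $[\frac18, \infty)$.
  Also, $0 \le h_n \le T$ implies $\xi_n \ge e^{-\beta T}$, so we always have
  $\log W_n \ge -2\beta T \ge -T$.
  Since $\log \omega \le 2$, it follows that
  \begin{equation*}
    \log W_n \ge \log \omega - 8 |W_n - \omega|
    - (T + 2) \mathbf{1}\{W_n < \tfrac18\}.
  \end{equation*}
  Take expectations, and use $8 \sqrt{24} \le 40$ and~\eqref{eqn:small-W}.
\end{proof}

The second use controls the variance term in Lemma~\ref{lemma:weights}.
This bound keeps the dimension out of the $\sqrt{T}$ term of
Corollary~\ref{corollary:lipschitz}.

\begin{lemma}
  \label{lemma:variance}
  Let $c_k = \E_p f_k$.
  For each $1 \le k \le n$,
  \begin{equation*}
    \E\bigg[\sum_{j = 1}^m w_{k,j}(0) \big(f_k(Y_j) - c_k\big)^2\bigg]
    \le 160 v + 8^{-m}.
  \end{equation*}
\end{lemma}
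\begin{proof}
  Because $\eta = 2\beta$, the untilted weights are
  $w_{k,j}(0) = \xi_{k-1}(Y_j)^2/(m W_{k-1})$.
  The sum in the statement never exceeds $1$, and so it is at most
  \begin{equation*}
    \frac{8}{m} \sum_{j = 1}^m \xi_{k-1}(Y_j)^2 \big(f_k(Y_j) - c_k\big)^2
    + \mathbf{1}\{W_{k-1} < \tfrac18\}.
  \end{equation*}
  Condition~\eqref{eqn:subgaussian} implies
  $p(|f_k - c_k| \ge a) \le 2 e^{-a^2/(2v)}$, whence
  $\E_p (f_k - c_k)^4 \le 16 v^2$.
  By Cauchy--Schwarz and Lemma~\ref{lemma:moments}, the first term has
  expectation at most $8 \sqrt{24} \cdot 4 v \le 160 v$.
  Inequality~\eqref{eqn:small-W} handles the second.
\end{proof}

\subsection{Completing the proof}

By convexity, $f_k(x_k) \le \ip{w_k(Z_k)}{g_k}$.
Given the particles, the vectors $g_k$ are fixed, so
Lemma~\ref{lemma:weights} applies conditionally.
Its leading term is
\begin{equation*}
  -\frac{1}{2\beta} \log\bigg(\frac{1}{m} \sum_{j = 1}^m
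  e^{-2 \beta h_n(Y_j)}\bigg)
  = -\frac{1}{\beta} \log \E_p e^{-\beta h_n} - \frac{1}{2\beta} \log W_n.
\end{equation*}
Averaging over the particles and using Lemmas~\ref{lemma:gain}
and~\ref{lemma:variance}, we obtain
\begin{align*}
  \E\bigg[\sum_{k = 1}^n f_k(x_k)\bigg]
  & \le -\frac{1}{\beta} \log \E_p e^{-\beta h_n}
  - \frac{\log(1 + 4 \TV(p_n, p)^2)}{2\beta} + 320 e \beta v n \\
  & \qquad + \frac{1}{2\beta} \Big[\theta + \frac{40}{\sqrt{m}}
    + (T + 2 + 4 e \beta^2 n) 8^{-m}\Big].
\end{align*}
We have $\theta \le \gamma/4$ and $T + 2 + 4 e \beta^2 n \le 5T$.
By~\eqref{eqn:m-large}, the bracketed quantity is therefore at most
$\gamma/2$, which proves Proposition~\ref{proposition:epoch}.

\section{Proof of Theorem~\ref{theorem:experts}}
\label{sec:proof-experts}

Lemma~\ref{lemma:moments} has no analogue on a finite set of experts, since
an expert of tiny weight can take the lead without any particle noticing.
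We guard against this by running a learner with a shorter horizon next to
the particles, which truncates the range of the losses.
Peng and Zhang~\cite{PengZh23} use a recursive truncation of this kind to
save memory.
We combine it with the observation of Bhaskara et
al.~\cite{BhaskaraGoImKoMu23} that the better of two draws from exponential
weights has regret independent of the horizon.

We need that observation in the following form.
Let $U, U'$ be independent copies of a random variable whose values lie in an
interval of length $1/\beta$.
Since $e^{-a} \le 1 - a + a^2$ for $|a| \le 1$,
\begin{equation*}
  \log \E e^{-\beta (U - \E U)} \le \beta^2 \Var(U)
  = \frac{\beta^2}{2} \E (U - U')^2 \le \frac{\beta}{2} \E|U - U'|.
\end{equation*}
Rearranging gives
\begin{equation}
  \label{eqn:two-draws}
  \E \min\{U, U'\} = \E U - \tfrac12 \E|U - U'|
  \le -\frac{1}{\beta} \log \E e^{-\beta U}.
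\end{equation}
The next lemma multiplies the horizon by $K$, but multiplies the inherited
regret only by $\log N$.

\begin{lemma}
  \label{lemma:recursion}
  Let $\mathcal{A}$ be an $\eps'$-private learner with regret at most
  $R > 0$ on all sequences of at most $n \le T$ rounds.
  For any integer $K \ge 1$ and any $\eps_0 \in (0, 1]$, there is an
  $(\eps' + 2 \eps_0)$-private learner whose regret on all sequences of at
  most $K n$ rounds is at most
  \begin{equation*}
    R \log N + O(1) K \Big(\sqrt{n} + \frac{\log N + \ell^2}{\eps_0}\Big).
  \end{equation*}
\end{lemma}
\begin{proof}
  Split the rounds into at most $K$ consecutive blocks of length $n$, the
  last of which may be shorter.
  Let $H_k(i)$ be the total loss of expert $i$ in block $k$.
  Define
  \begin{equation*}
    \bar{H}_k(i) \defeq \min\Big\{H_k(i),\, \min_{i'} H_k(i') + R\Big\},
    \qquad
    q_k(i) \propto \exp\Big(-\beta \sum_{k' < k} \bar{H}_{k'}(i)\Big),
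  \end{equation*}
  where in this proof $1/\beta \defeq R + 4K/\eps_0$.

  In block $k$, the new learner runs a fresh copy of $\mathcal{A}$ and draws
  two experts $I_k, I_k'$ independently from $q_k$.
  It mixes these three predictions using the weights of
  Lemma~\ref{lemma:weights}, with $m = 3$, privacy level $\eps_0$, and
  $1/\eta = \sqrt{n} + 24 \ell^2/\eps_0$.
  This choice of $\eta$ ensures $\theta \le 1$.

  For privacy, suppose one loss changes.
  Only one copy of $\mathcal{A}$ is affected, which costs $\eps'$.
  Only one function $\bar{H}_k$ changes, by at most $1$ in each coordinate.
  Each draw is thus $2\beta$-private, and all draws together cost at most
  $4 K \beta \le \eps_0$.
  Neither the copies nor the draws use the mixing weights.
  Given their outputs, only one three-dimensional loss vector changes, so
  the weights cost a further $\eps_0$.
  Now apply (P3).

  For the regret, let $A_k$ be the total loss of the copy of $\mathcal{A}$ in
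  block $k$.
  Conditionally on that copy and on $I_k, I_k'$, Lemma~\ref{lemma:weights}
  bounds the expected loss in the block by
  \begin{equation*}
    \min\{A_k, H_k(I_k), H_k(I_k')\} + \frac{1 + \log 3}{\eta} + e \eta n.
  \end{equation*}
  The last two terms are at most $O(1)(\sqrt{n} + \ell^2/\eps_0)$.
  The variable $A_k$ is independent of $(I_k, I_k')$, and
  $\E A_k \le \min_i H_k(i) + R$.
  Because the minimum is concave, Jensen's inequality gives the first bound
  in
  \begin{equation*}
    \E \min\{A_k, H_k(I_k), H_k(I_k')\}
    \le \E \min\{\bar{H}_k(I_k), \bar{H}_k(I_k')\}
    \le -\frac{1}{\beta} \log \E_{q_k} e^{-\beta \bar{H}_k}.
  \end{equation*}
  The second bound is~\eqref{eqn:two-draws}, which applies because the values
  of $\bar{H}_k$ lie in an interval of length $R \le 1/\beta$.
  Summed over $k$, the right side telescopes to
  \begin{equation*}
    -\frac{1}{\beta} \log\bigg(\frac{1}{N} \sum_{i = 1}^N
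    e^{-\beta \sum_k \bar{H}_k(i)}\bigg)
    \le \min_i \sum_k H_k(i) + \frac{\log N}{\beta}.
  \end{equation*}
  Substituting the value of $\beta$ finishes the proof.
\end{proof}

It remains to iterate the lemma.
Let $J \ge 1$ be the least integer with $\Gamma^{J(J+1)/2} \ge T$, and set
\begin{equation*}
  n_j \defeq \big\lceil T \, \Gamma^{-j(j+1)/2} \big\rceil
  \quad \mbox{for } 0 \le j \le J,
  \qquad \eps_0 \defeq \frac{\eps}{2J}.
\end{equation*}
Then $n_0 = T$, $n_J = 1$, and $n_{j-1} \le \Gamma^j n_j$.
For horizon $n_J = 1$, a constant prediction is $0$-private and has regret at
most $1$.
Apply Lemma~\ref{lemma:recursion} with $n = n_j$ and $K = \Gamma^j$, for
$j = J, J - 1, \ldots, 1$.
The result is an $\eps$-private learner for horizon $T$.

Using $\log N \le \Gamma/2$ and
$\sqrt{n_j} \le 1 + \sqrt{T}\, \Gamma^{-j(j+1)/4}$, we can bound its regret
by
\begin{equation*}
  \Gamma^J + O(1) \sum_{j = 1}^J 2^{-j} \, \Gamma^{2j - 1}
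  \Big(\sqrt{T}\, \Gamma^{-j(j+1)/4} + \frac{\Gamma \ell^2}{\eps_0}\Big).
\end{equation*}
Every integer $j$ satisfies
$2j - 1 - j(j+1)/4 = 2 - (j - 3)(j - 4)/4 \le 2$, so
\begin{equation*}
  \Reg_T \le O(1) \Big(\Gamma^2 \sqrt{T}
  + \frac{J \ell^2 \, \Gamma^{2J}}{\eps}\Big).
\end{equation*}
Finally, $\Gamma \ge 2$ implies $J \le \ell$.
The minimality of $J$ gives $(J - 1)^2 \le 2 \log T/\log \Gamma$, and hence
$\Gamma^{2J} \le \Gamma^2 \exp(\sqrt{8 \log T \log \Gamma})$.
This proves the theorem.

\subsection*{Statement on AI Use}
An AI model developed the proofs and wrote this paper.

\appendix

\section{Technical proofs}

\subsection{Standard privacy facts}
\label{sec:facts}

The first three facts are in~\cite[Ch.~3 and App.~B]{DworkRo14}, and the
fourth is in~\cite{BunSt16}.
\begin{enumerate}[leftmargin=*,label=(P\arabic*)]
\item
  If a vector changes by at most $\Delta$ in $\ell_1$-norm between
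  neighboring inputs, then adding independent $\Lap(b)$ noise to its
  coordinates is $(\Delta/b)$-private.
\item
  Suppose each of the statistics $Q_1, Q_2, \ldots$ changes by at most
  $\Delta$ between neighboring inputs.
  Let $\nu \sim \Lap(b)$ and $\nu_t' \sim \Lap(2b)$ be independent, and fix
  $a \in \R$.
  Reporting the first $t$ with $Q_t + \nu_t' \ge a + \nu$, or that there is
  none, is $(2\Delta/b)$-private.
\item
  Post-processing preserves privacy.
  Under adaptive composition, the parameters $\eps$ add, and so do the
  parameters $\delta$.
\item
  Call a mechanism \emph{$\rho$-concentrated private} if its laws on
  neighboring inputs satisfy $D_\alpha(P \,\|\, P') \le \alpha \rho$ for all
  $\alpha > 1$.
  This property survives post-processing, and the parameters $\rho$ add under
  adaptive composition.
  An $\eps$-private mechanism is $(\eps^2/2)$-concentrated private.
  A $\rho$-concentrated private mechanism is
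  $(\rho + 2\sqrt{\rho \log(1/\delta)}, \delta)$-private for every
  $\delta \in (0,1)$.
\end{enumerate}

\subsection{Proof of Lemma~\ref{lemma:weights}}
\label{sec:proof-weights}

Set $g_k = 0$ for $k > T$, and let $\sigma = m \ell/\eps_0$.
Consider the dyadic subintervals $I$ of $\{1, \ldots, 2^\ell\}$ with lengths
$1, 2, \ldots, 2^{\ell - 1}$.
For each, form $\sum_{k \in I} g_k - \zeta_I$, where the vectors $\zeta_I$
have independent $\Lap(\sigma)$ coordinates.
Each round belongs to $\ell$ of the intervals, so by (P1) this collection is
$\eps_0$-private.

For $k \le T$, the set $\{1, \ldots, k - 1\}$ is a disjoint union of at most
$\ell$ of the intervals.
Let $Z_k$ be the sum of their noise vectors, padded with fresh independent
copies so that it has exactly $\ell$ summands.
Then $G_{k-1} - Z_k$, and hence $w_k(Z_k)$, is a post-processing of the
private collection.

All the $Z_k$ have the law of a single vector $Z$.
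A $\Lap(\sigma)$ variable $\zeta$ has $\E e^{\zeta/(2\sigma)} = \frac43$, so
$\E \exp(\linf{Z}/(2\sigma)) \le 2 m e^\ell$.
Because $4 \eta \sigma \le \theta \le 1$, Jensen's inequality gives
\begin{equation}
  \label{eqn:tilt-size}
  \E e^{2 \eta \linf{Z}} \le (2 m e^\ell)^{4 \eta \sigma} = e^\theta \le e
  \quad \mbox{and} \quad
  2 \, \E \linf{Z} \le \frac{\theta}{\eta}.
\end{equation}

The losses are fixed, so the expected loss in round $k$ depends only on the
marginal law of $Z_k$.
We may therefore replace every $Z_k$ by the same vector $Z$.
For a fixed $z$, apply $e^{-a} \le 1 - a + a^2$ with
$a = \eta(g_{k,j} - c_k) \in [-1, 1]$ to get
\begin{equation*}
  \ip{w_k(z)}{g_k}
  \le -\frac{1}{\eta} \log \sum_j w_{k,j}(z) e^{-\eta g_{k,j}}
  + \eta \sum_j w_{k,j}(z) (g_{k,j} - c_k)^2.
\end{equation*}
Over $k \le n$, the logarithms telescope to
$-\frac{1}{\eta} \log \sum_j w_{1,j}(z) e^{-\eta G_{n,j}}$.
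Moreover,
\begin{equation*}
  w_{1,j}(z) \ge \frac{e^{-2\eta \linf{z}}}{m}
  \quad \mbox{and} \quad
  w_{k,j}(z) \le e^{2 \eta \linf{z}} w_{k,j}(0).
\end{equation*}
Substitute these bounds, set $z = Z$, and take expectations
using~\eqref{eqn:tilt-size}.

\subsection{The lower bound in fixed dimension}
\label{sec:lower}

Regret of order $\sqrt{T}$ is unavoidable even without
privacy~\cite{CesaBianchiLu06}, so we may assume
$\delta \le \eps \le \frac14$.
Choose $a, a' \in X$ at distance $1$, and let $f(x) = \ip{x - a}{a' - a}$.
This function is $1$-Lipschitz and maps $X$ onto $[0,1]$.
(For experts, take $f(x) = x_1$.)

Let $n = \min\{T, \lfloor 1/(4\eps) \rfloor\}$.
Consider two sequences whose first $n$ losses are all $f$ and all $1 - f$,
respectively, and whose remaining losses vanish.
On neighboring inputs, the laws of an $(\eps,\delta)$-private learner differ
by at most $\eps + \delta \le 2\eps$ in total variation.
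On our two sequences, they therefore differ by at most
$2 n \eps \le \frac12$.
The two regrets sum to
\begin{equation*}
  \sum_{t \le n} \big(\E_P f(x_t) + 1 - \E_{P'} f(x_t)\big)
  \ge \frac{n}{2},
\end{equation*}
so one of them is at least $n/4$.

\end{document}
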